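# Hitting time for Bessel processes—existence of a density for an arbitrary continuous boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Lebesgue decomposition of the law of the first time a Brownian motion, a Bessel process or a Cox–Ingersoll–Ross process reaches a curved boundary. The boundary is only assumed to be continuous. The absolutely continuous part is the restriction of the law to the set of times at which an explicit square integral of the boundary converges, and its density is positive almost everywhere on that set. Sufficiency comes from a local version of the method of images. Necessity comes from viewing the curve as the free boundary of an obstacle problem whose source is the law of the hitting time.

## 1. Introduction

This paper asks for which curved boundaries the hitting time has a density. Such times model the firing of a neuron or the moment an interest rate reaches a barrier, and the boundary then contains an input signal which may be very irregular.

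The usual methods concern regular boundaries. The method of images of Daniels [7] and Lerche [14] produces special curves with an explicit density. Deaconu and Herrmann [8] adapted it to Bessel processes and built the walk on moving spheres upon it; see [9] for noninteger dimensions. Exact simulation by rejection [10, 13] also starts from a Brownian first passage density. For $C^1$ boundaries, the existence of a density goes back to Strassen [21]; see also Peskir [19].

Rougher curves have been studied in harmonic analysis, where the hitting law is called caloric measure. Kaufman and Wu [12] constructed a $1/2$-Hölder curve with a singular law. Lewis and Silver [16] proved absolute continuity when the modulus of continuity $m$ satisfies $\int_0 m(h)^2h^{-2}dh<\infty$. Lewis and Murray [15] obtained the $A_\infty$ property, a uniform and scale invariant form of absolute continuity, when the half derivative is in BMO. Bortz, Hofmann, Martell and Nyström [4] proved the converse for $1/2$-Hölder graphs, in all space dimensions. In neuroscience, Taillefumier and Magnasco [22] described a transition to singular firing times at the Hölder exponent $1/2$.

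We assume neither Hölder continuity nor any uniform estimate. For every continuous curve $l$, we show that the absolutely continuous part of the hitting law is its restriction to the set of times $t$ where
$$\int\frac{\Delta(t,s)^2}{(t-s)^2}\,ds<\infty .$$
Here $\Delta(t,s)$ is the increment $l(s)-l(t)$ after the thin upward peaks of $l$ have been cut off. This is an analogue, for the heat equation in one space dimension, of McMillan's twist point theorem [17] and of the rectifiability theorem for harmonic measure [1]. To our knowledge, no necessary and sufficient condition was known for general continuous curves.

The proof uses two tools. The first is a reflection about a horizontal line, which controls the oscillations of the hitting law by those of the curve. The second is the obstacle formulation of the inverse first passage problem [6]. It shows that the curve is flat wherever the law has a finite positive derivative, and this replaces the Hölder hypothesis.

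Section 2 treats Brownian motion. Section 3 gives examples, and Section 4 extends the result to Bessel and Cox–Ingersoll–Ross processes. A martingale lemma is proved in the Appendix.

## 2. Hitting time of a continuous boundary

Let $B$ be a standard Brownian motion starting from $0$, and let $l:[0,\infty)\to\mathbb R$ be continuous with $l(0)>0$. Set
$$\tau=\inf\{t>0;\ B_t\ge l(t)\},\qquad \omega(dt)=\mathbb P(\tau\in dt)\quad\text{on }(0,\infty).$$
The measure $\omega$ has no atoms. We write $f(t)$ for the derivative of $t\mapsto\omega(0,t]$ where it exists. For $|s-t|\le t/2$, define
$$\Delta(t,s)=\min_{|r-s|\le|t-s|}\bigl\{l(r)+\sqrt{|r-s|}\bigr\}-l(t),$$
$$\mathcal R=\Bigl\{t>0;\ \int_{|s-t|\le t/2}\frac{\Delta(t,s)^2}{(t-s)^2}\,ds<\infty\Bigr\}.\tag{2.1}$$

**Theorem 2.1.** *On $\mathcal R$, the measure $\omega$ and Lebesgue measure are mutually absolutely continuous. On the complement of $\mathcal R$, they are mutually singular. In particular, $\omega$ has a density if and only if it is carried by $\mathcal R$, and $\omega$ is singular if and only if $\mathcal R$ has Lebesgue measure zero.*

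*If $l$ is locally $1/2$-Hölder, the same statements hold with $\Delta(t,s)$ replaced by $l(s)-l(t)$ in (2.1).*

Let $D=\{(s,x);\ s>0,\ x<l(s)\}$ and $\mathcal L=\partial_s-\frac12\partial_x^2$. Solutions of $\mathcal Lv=0$ are called caloric. We write $p_r$ for the centered Gaussian density of variance $r$, and $P_r$ for convolution with $p_r$.

Let $u(s,\cdot)$ be the density of $B_s$ on $\{\tau>s\}$. It is positive and caloric in $D$, and zero outside. Time reversal gives, for $0<s_0<s$,
$$u(s,x)=\mathbb E\bigl[u(s_0,x+B_{s-s_0});\ x+B_r<l(s-r)\text{ for all }r\le s-s_0\bigr].\tag{2.2}$$
The function $F(s,x)=\mathbb P(\tau>s,\ B_s>x)$ is continuous for $s>0$, nonincreasing in $x$, and positive exactly on $D$. By the Markov property,
$$F(s,x)=P_{s-s_0}F(s_0,\cdot)(x)-\int_{s_0}^s\mathbb P\bigl(x+B_{s-r}<l(r)\bigr)\,\omega(dr).\tag{2.3}$$
Hence $\mathcal LF=-\mathbf 1_D\,\omega(ds)\,dx$ in the sense of distributions.

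We set $I(t,h)=[t-h,t+h]$ and $x_-=\max(-x,0)$. For a $1/2$-Hölder function $g:\mathbb R\to\mathbb R$, we put
$$J_g(t)=\int_{|s-t|\le1}\frac{(g(s)-g(t))^2}{(s-t)^2}\,ds .$$
The constants $c,C$ may change from line to line.

*Fundamental idea.* Each of the conditions $t\in\mathcal R$ and $0<f(t)<\infty$ forces the boundary to look horizontal near $t$ under Brownian scaling. At such times $u$ is nearly linear, and the oscillations of $\omega$ and $l$ can be compared scale by scale.

### 2.1. Flat times

For fixed $t>0$, let $l_h(s)=(l(t+hs)-l(t))/\sqrt h$. We say that $t$ is *flat* if $\min_Jl_h\to0$ as $h\downarrow0$, for every compact interval $J$ of positive length. For a compact interval $I\subset(0,\infty)$, the function
$$g_I(s)=\min_{r\in I}\{l(r)+\sqrt{|r-s|}\}$$
is $1/2$-Hölder on $\mathbb R$.

**Lemma 2.2.** *Every $t\in\mathcal R$ is flat. If $t$ is flat and $I$ is a small enough neighborhood of $t$, then $g_I(s)=l(t)+\Delta(t,s)$ for all $s$ near $t$.*

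*Proof.* Let $t\in\mathcal R$ and $0<\eta<1$. If $r\neq t$ and $l(r)\le l(t)-\eta\sqrt{|r-t|}$, then $\Delta(t,s)\le-\frac\eta2\sqrt{|r-t|}$ whenever $|s-r|\le\eta^2|r-t|/4$. These $s$ contribute at least $c\eta^4$ to (2.1), so such $r$ cannot accumulate at $t$. Thus $\liminf\min_Jl_h\ge0$ for every $J$.

By convergence of (2.1), the middle third of $J$ contains points $s_h$ with $\Delta(t,t+hs_h)=o(\sqrt h)$. The corresponding minimizers $t+hr_h$ have $r_h$ bounded and $l_h(r_h)+\sqrt{|r_h-s_h|}\to0$. By the first part, both terms tend to zero. So $t$ is flat.

Now let $t$ be flat, and take $I$ such that $l(r)\ge l(t)-\frac14\sqrt{|r-t|}$ on $I$. For $s$ near $t$, flatness gives $\Delta(t,s)\le\frac14\sqrt{|s-t|}$. If $r\in I$ and $|r-s|>|t-s|$, then $l(r)+\sqrt{|r-s|}>l(t)+\frac14\sqrt{|s-t|}$. Such $r$ do not affect the minimum defining $g_I(s)$. ∎

**Lemma 2.3.** *Let $t$ be flat. Then $\omega(I(t,h))>0$ and, as $h\downarrow0$:*

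1. *$\sqrt h\,u(t+hs,l(t)+\sqrt h\,x)/\omega(I(t,h))\to x_-$, locally uniformly on $\mathbb R^2$;*
2. *$\omega(t+hJ)/\omega(I(t,h))\to|J|/2$ for every bounded interval $J$;*
3. *for all small $h$ and all $y\ge0$,*
$$\mathbb P\Bigl(\tau>t-h,\ \max_{I(t,h)}B\ge l(t)+y\sqrt h\Bigr)\le Ce^{-y}\,\omega(I(t,h)).$$

*Proof.* Put $u_h(s,x)=u(t+hs,l(t)+\sqrt h\,x)$ and $m(h)=\sup_{[-1,1]^2}u_h$. It suffices to consider dyadic $h\le t/2$.

*Step* 1. Let $n(h)=\min_{[-2,-1]}u_h(-1,\cdot)$, which is positive for small $h$. Consider a Brownian motion started in $\Lambda^{-1/2}[-2,-1]$, with $\Lambda\geq2$. With probability at least $c\Lambda^{-1/2}$, it stays negative until time $1-1/\Lambda$ and ends in $[-2,-1]$. By flatness and (2.2),
$$\liminf_{h\to0}n(h/\Lambda)/n(h)\ge c\Lambda^{-1/2}.$$
Choose for $\Lambda$ a large power of $2$. Since $m(4h)\ge n(h)$, the ratio $m(h)/h^{3/4}$ is unbounded.

*Step* 2. Call $h$ a record if this ratio is at least as large at $h$ as at all larger dyadic scales. There are arbitrarily small records. Since $u$ is bounded for times larger than $t/2$, at a record the function $v_h=u_h/m(h)$ satisfies
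$$v_h(s,x)\le C(1+|s|+x^2)^{3/4}\qquad\text{for }h|s|\le t/4.\tag{2.4}$$
Along a subsequence of any sequence of records, $v_h$ converges on $\{x<0\}$ to a caloric function $v$.

Let $|s|\le R$ and $-\delta\le x\le R$, and apply (2.2) over a rescaled time interval of length one. For every $\eta>0$ and small $h$, each subinterval of $[-R-1,R]$ of length $\eta$ contains a time where $l_h\le\eta$. So the survival probability in (2.2) is asymptotically at most $\mathbb P(\max_{[0,1]}B\le\delta)\le\delta$, uniformly in $(s,x)$. By Cauchy–Schwarz and (2.4), $v_h(s,x)\le C_R\sqrt\delta+o(1)$.

The convergence is therefore locally uniform on $\mathbb R^2$, with $v=0$ for $x\ge0$. The odd reflection of $v$ is an entire caloric function satisfying (2.4), hence a multiple of $x$. The normalization gives $v=x_-$.

In particular $m(h/2)/m(h)\to2^{-1/2}$ along records. So if $h$ is a small record, $h/2$ is one too. All small dyadic $h$ are records, and $v_h\to x_-$.

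*Step* 3. Choose $s_0\in[-3,-2]$ with $l_h(s_0)\le1$. The probability in (3) is at most
$$\sqrt h\,m(h)\int_{-\infty}^1v_h(s_0,x)\,\mathbb P\bigl(x+\max_{[0,4]}B\ge y\bigr)dx\le Ce^{-y}\sqrt h\,m(h).$$
The measure $-\mathcal Lv_h$ is the rescaled law of $(\tau,B_\tau)$ divided by $\sqrt h\,m(h)$. It converges vaguely to $-\mathcal Lx_-=\frac12ds\,\delta_0(dx)$. On bounded time intervals no mass escapes to $x=-\infty$, by flatness. None escapes to $x=+\infty$, by the last estimate used at fixed multiples of $h$. Hence $\omega(t+hJ)\sim\frac12|J|\sqrt h\,m(h)$, and the three assertions follow. ∎

We shall use the following dyadic notation twice. Let $E$ be compact and $h_1$ dyadic. Let $\mathcal T$ be the family of half-open dyadic intervals $Q$ with $|Q|\le h_1$ whose closed triple $3Q$ meets $E$. Let $\mathcal W$ be the family of halves of members of $\mathcal T$ which are not in $\mathcal T$. The members of $\mathcal W$ are disjoint and cover $Q\setminus E$ for every $Q\in\mathcal T$. We denote by $s^*$ a point of $E$ nearest to $s$.

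### 2.2. The method of images and the existence of a density

**Lemma 2.4.** *Let $h\le t/2$. Let $\varphi$ be supported in $I(t,h)$, with $\int\varphi\,ds=0$ and Lipschitz constant at most $1/h$. Then*
$$\Bigl|\int\varphi\,d\omega\Bigr|\le\frac{C|l(t)|h^2}{t^{5/2}}+C\int_0^{t+h}\frac{h^2\,|l(s)-l(t)|}{(h+|t-s|)^{5/2}}\,\omega(ds)+\frac2h\int_{I(t,h)}F(s,l(t))\,ds .$$

*Proof.* We may assume that $\varphi$ is smooth. Let $T_y$ be the hitting time of the level $y\ge0$ by $B$. We define $\Psi$ below the level $l(t)$, and extend it by its image:
$$\Psi(s,l(t)-y)=\mathbb E\,\varphi(s+T_y),\qquad\Psi(s,l(t)+y)=2\varphi(s)-\mathbb E\,\varphi(s+T_y).$$
Then $\Psi$ is $C^1$, $\Psi_{xx}$ is bounded, $\Psi=0$ for $s\ge t+h$, and
$$\Psi_s+\tfrac12\Psi_{xx}=2\varphi'(s)\mathbf 1_{\{x>l(t)\}}.$$
Itô's formula up to time $\tau\wedge(t+h)$ gives
$$\int\Psi(s,l(s))\,\omega(ds)=\Psi(0,0)+2\int\varphi'(s)F(s,l(t))\,ds.\tag{2.5}$$

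The density of $T_y$ at $r$ is $-p_r'(y)$. Therefore
$$\partial_y\mathbb E\,\varphi(s+T_y)=2\int_0^\infty\varphi'(s+r)p_r(y)\,dr,$$
which is at most $Ch^{-1/2}$ in absolute value. If $s\le t-2h$, we integrate by parts twice, using that $\varphi$ has a primitive supported in $I(t,h)$ and that $|\partial_r^2p_r|\le Cr^{-5/2}$. In all cases,
$$|\Psi_x(s,x)|\le Ch^2(h+|t-s|)^{-5/2}.$$
Since $\Psi(s,l(t))=\varphi(s)$ and $\varphi(0)=0$, the result follows from (2.5). ∎

**Proposition 2.5.** *Let $g$ be $1/2$-Hölder. Let $S$ be a Borel set of flat times on which $g=l$ and $J_g<\infty$. Then $\omega$ and Lebesgue measure are mutually absolutely continuous on $S$.*

*Proof.* Let $\mu$ be either $\omega$ or Lebesgue measure, and write $I_k=I(t,2^{-k})$. We show that $\omega(I_k)/|I_k|$ has a limit in $(0,\infty)$ for $\mu$-a.e. $t\in S$. This suffices, because the ratio tends to $f$ Lebesgue-a.e., and to infinity a.e. for the singular part of $\omega$.

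*Step* 1. By Lemma 2.3 and inner regularity, we may work on a compact set $E\subset S$ on which $J_g$ is bounded and the following hold for all $e\in E$ and $h\le h_0$:

- $l\ge l(e)-\sqrt h$ on $I(e,h)$;
- Lemma 2.3(3) holds at $e$, with a fixed constant;
- $0<\omega(J)/|J|\le2^{1/6}\omega(J')/|J'|$ for all intervals $J,J'\subset I(e,h)$ of length at least $h/100$.

Form $\mathcal T$ and $\mathcal W$ with $h_1\le\min(h_0,1)/100$. Let $Q\in\mathcal T$, let $Q'\in\mathcal T\cup\mathcal W$ be contained in $Q$, and put $\lambda=|Q'|/|Q|$. Iterating the last property gives, for both choices of $\mu$,
$$\lambda^{7/6}\le\mu(Q')/\mu(Q)\le\lambda^{5/6},\qquad\mu(3Q)\le C\mu(Q).\tag{2.6}$$

*Step* 2. Let $g_Q$ be the mean of $g$ over $Q$. Put
$$\gamma(Q)^2=|Q|^{-2}\int_{3Q}(g-g_Q)^2ds\quad(Q\in\mathcal T),\qquad\gamma(Q)=1\quad(Q\in\mathcal W).$$
If $s\in Q\in\mathcal T$, then $\gamma(Q)^2\le C|Q|^{-2}\int_{I(s^*,4|Q|)}(g-g(s^*))^2$. Thus $\sum_{Q\ni s}\gamma(Q)^2\le1+CJ_g(s^*)$, and $\sum_Q\gamma(Q)^2\mu(Q)<\infty$.

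For $Q\in\mathcal T$, define
$$\Gamma(Q)=\sum_{Q'\subset Q,\ Q'\in\mathcal T\cup\mathcal W}\lambda^{4/3}\gamma(Q').$$
By Cauchy–Schwarz and (2.6), $\Gamma(Q)^2\mu(3Q)\le C\sum_{Q'\subset Q}\lambda^{1/6}\gamma(Q')^2\mu(Q')$. Hence $\sum_Q\Gamma(Q)^2\mu(3Q)<\infty$. Using $J_g(t)<\infty$ once more, we see that the numbers
$$\beta_k(t)=\sum_{|Q|=2^{-k},\ t\in3Q}\bigl(\Gamma(Q)+2^{k/2}|g_Q-l(t)|\bigr)$$
are square summable for $\mu$-a.e. $t\in E$. Fix such a $t$.

*Step* 3. We claim that, for large $k$,
$$2^{k/2}\int_{I_k}|l-l(t)|\,d\omega+2^k\int_{I_k}F(s,l(t))\,ds\le C\beta_k(t)\,\omega(I_k).\tag{2.7}$$
The intervals $Q$ in the definition of $\beta_k(t)$ cover $I_k$. Take one of them, and let $s\in Q$. Put $e(s)=s$ if $s\in E$. If $s\in W\in\mathcal W$, let $e(s)=e_W$ be a point of $E$ in the triple of the parent of $W$. Telescoping the means of $g$ gives
$$|l(e(s))-l(t)|\le|g_Q-l(t)|+C\sum_{s\in Q'\subset Q}\gamma(Q')|Q'|^{1/2},$$
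where $Q'$ ranges over $\mathcal T\cup\mathcal W$. By (2.6), the mean of the right-hand side over $Q$ is at most $C\beta_k(t)2^{-k/2}$, both for $\omega$ and for Lebesgue measure.

The properties of Step 1, used at $e_W$ with $h=8|W|$, give
$$\int_W|l-l(e_W)|\,d\omega\le C|W|^{1/2}\omega(W),\qquad\sup_{s\in W}F(s,l(e_W))\le C\omega(W).$$
Moreover $F(s,l(s))=0$, and Lemma 2.3(1) at $t$ gives
$$F(s,l(t))\le F(s,l(e(s)))+C2^{k/2}\omega(I_k)\,|l(e(s))-l(t)|.$$
By (2.6), the terms coming from the intervals $W\subset Q$ contribute at most $C\Gamma(Q)\omega(Q)$ to (2.7). This proves the claim.

*Step* 4. Let $\alpha_k(t)$ be the supremum of $|\int\varphi\,d\omega|/\omega(I_k)$ over the functions of Lemma 2.4 with $h=2^{-k}$. Split the first integral of that lemma into dyadic annuli around $t$. Use (2.7) and the bound $\omega(I_j)\le2^{7(k-j)/6}\omega(I_k)$, valid for $k_0\le j\le k$. We obtain
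$$\alpha_k(t)\le C2^{-5k/6}+C\sum_{j=k_0}^k2^{-5(k-j)/6}\beta_j(t).$$
So $\sum_k\alpha_k(t)^2<\infty$, and Proposition A.1 completes the proof. ∎

### 2.3. Regularity of the boundary where the density is positive

The next statement holds at each individual time. Its proof borrows from the theory of the obstacle problem: Steps 1 and 3 adapt standard arguments (see [2, 5]), and the alternative between two limiting shapes is in the spirit of Blank [3].

**Proposition 2.6.** *If $f(t)$ exists and $0<f(t)<\infty$, then $t$ is flat.*

*Proof.* Write $f=f(t)$.

*Step* 1. *Quadratic estimates.* Let $m(R)$ be the supremum of $F$ over $\{s>0,\ |s-t|\le R^2,\ |x-l(t)|\le R\}$. Fix a large $\Lambda$ and, for small $R$, let $s_0=t-\Lambda^2R^2$. Since $F(t,l(t))=0$, (2.3) gives
$$P_{t-s_0}F(s_0,\cdot)(l(t))\le2f\Lambda^2R^2 .$$
For $(s,x)$ in the above box and $|y-l(t)|\le\Lambda^{3/2}R$, we have $p_{s-s_0}(y-x)\le2p_{t-s_0}(y-l(t))$. Since $F(s,\cdot)\le P_{s-s_0}F(s_0,\cdot)$, it follows that
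$$m(R)\le4f\Lambda^2R^2+\sum_{j\ge0}2e^{-4^j\Lambda/8}\,m(2^{j+1}\Lambda^{3/2}R).$$
The number $M_r=\sup_{R\ge r}m(R)/R^2$ is finite. For $\Lambda$ large, we get $M_r\le C+M_r/2$ with $C$ independent of $r$. Thus $m(R)\le CR^2$.

For a lower bound, note that $F(s,x)+\omega(0,s]$ is caloric in $D$. Let $x<l(t)$. Let $\theta$ be the first $r$ at which $(t-r,x+B_r)\notin D$, or $|B_r|=R$, or $r=R^2$. Write $\bar F$ for the supremum of $F$ on $[t-R^2,t]\times[x-R,x+R]$. For small $R$, optional stopping gives
$$\tfrac f2\,\mathbb E\theta\le\mathbb E\,\omega(t-\theta,t]\le\mathbb E\,F(t-\theta,x+B_\theta)\le\bar F\,\frac{\mathbb E[B_\theta^2+\theta]}{R^2}=\frac{2\bar F\,\mathbb E\theta}{R^2}.$$
Hence $\bar F\ge fR^2/4$, and we may let $x\uparrow l(t)$.

*Step* 2. *Profiles.* Set $F_h(s,x)=F(t+hs,l(t)+\sqrt h\,x)/(fh)$. By (2.3), locally uniformly in $s_0<s$,
$$0\le P_{s-s_0}F_h(s_0,\cdot)-F_h(s,\cdot)\le s-s_0+o(1).$$
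With Step 1, this shows that every sequence $h\to0$ has a subsequence along which $F_h$ converges locally uniformly. Call the limits *profiles*. They form a compact set, invariant under the rescalings $\Phi\mapsto\Phi(r\,\cdot,\sqrt r\,\cdot)/r$. A profile $\Phi$ is nonincreasing in $x$ and satisfies
$$0\le\Phi\le C(|s|+x^2),\qquad\sup_{[-R^2,0]\times[-R,R]}\Phi\ge R^2/4.\tag{2.8}$$
Also $-1\le\mathcal L\Phi\le0$, with $\mathcal L\Phi=-1$ where $\Phi>0$. So $\Phi_s$ and $\Phi_{xx}$ are locally square integrable, and they vanish a.e. on $\{\Phi=0\}$. Therefore
$$\mathcal L\Phi=-\mathbf 1_{\{\Phi>0\}}.\tag{2.9}$$
If $\Phi$ and $\Phi'$ are nonnegative solutions of (2.9), then $(\Phi-\Phi')_+$ is subcaloric. In particular, a solution of quadratic growth is determined, from any time onward, by its values at that time.

*Step* 3. *Profiles are nonincreasing in time.* The upper estimate of Step 1 applies to $\Phi$ at each of its zeros, with a universal constant. Interior estimates for the caloric function $\Phi+s$ then show that $\Phi_s$ is bounded.

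Fix $\delta>0$, let $w=(\Phi(s,x)-\Phi(s-\delta,x))/\delta$, and suppose that $M=\sup w>0$. Given $\eta>0$, choose $(s_1,x_1)$ with $w(s_1,x_1)>M-\eta$. Since $w_+$ is bounded and subcaloric,
$$P_r\bigl(M-w_+(s_1-r,\cdot)\bigr)(x_1)\le\eta\qquad\text{for all }r>0 .$$
As $\eta$ is arbitrary, for each fixed $\Lambda>1$ the mean of $M-w_+$ over $[-\Lambda R^2,-R^2]\times[-R,R]$ tends to zero as $R\to\infty$. Since $w$ is bounded, its mean tends to $M$. But integration in $s$ and (2.8) bound this mean by $C/(\Lambda-1)$. This is impossible for large $\Lambda$.

Hence $\{\Phi>0\}=\{x<\lambda(s)\}$, with $\lambda$ nonincreasing and possibly infinite. By (2.8), $\lambda(s)\ge0$ for $s<0$. So every profile is positive on the quadrant $\{s<0,\ x<0\}$.

*Step* 4. *A lower bound for the slope.* Let $n(h)=\min_{[-2,-1]}(-\partial_xF_h)(-1,\cdot)$. For $a\le1/2$, (2.2) gives
$$n(ah)\ge a^{-1/2}q(a,h)\,n(h).$$
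Here $q(a,h)$ is the least probability, over starting points in $\{-a\}\times\sqrt a\,[-2,-1]$, that the backward Brownian motion stays below $l_h$ until time $-1$ and ends in $[-2,-1]$. By Step 3, $q(a,h)$ is bounded below for small $h$ and $a$ in any compact subset of $(0,1/2]$.

Suppose that $n(h)\to0$ along a sequence with profile $\Phi$. By the strong maximum principle for $-\Phi_x$, the function $\Phi(-1,\cdot)$ is a positive constant on $(-\infty,\lambda(-1))$, hence on $\mathbb R$. Forward uniqueness and (2.8) give $\Phi=(-s)_+$ for $s\ge-1$. The killing then disappears in the limit, so $\liminf q(a,h)\ge c_0$ along the sequence, with $c_0>0$ independent of $a$.

Fix $a=c_0^2/4$. We have shown that there is $\eta>0$ such that, for small $h$, $n(h)\le\eta$ implies $n(ah)\ge n(h)$. In all cases $n(a'h)\ge c\,n(h)$ for $a'\in[a/2,1/2]$. It follows that $\liminf_{h\to0}n(h)>0$. Thus
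$$\Phi_x(-1,-1)<0\qquad\text{for every profile.}\tag{2.10}$$

*Step* 5. *Identification.* The values $\lambda(-1)$ are bounded over all profiles. Otherwise, by compactness, some profile would satisfy $\mathcal L\Phi=-1$ on $\{s<-1\}$. By (2.8) it would be a polynomial there. Being nonnegative and monotone in $x$, it would not depend on $x$, contrary to (2.10).

Fix a profile. By scaling, $b(r)=\lambda(-r)/\sqrt r$ is nonnegative and bounded. The function
$$N(r)=\int\Phi(-r,x)\,p_r''(x)\,dx$$
is bounded by (2.8), and (2.9) gives
$$N'(r)=p_r'(\lambda(-r))=-\,b(r)\,p_1(b(r))/r.\tag{2.11}$$
So $\int_0^\infty b(r)\,dr/r<\infty$. Since $b(r')\ge b(r)/2$ for $r'\in[r,4r]$, we get $b(r)\to0$ as $r\to0$ and as $r\to\infty$.

Let $\Phi^*$ be a limit of rescalings of $\Phi$ with $r\to0$ or $r\to\infty$. On $\{s<0\}$, the function $\Phi^*-x_-^2$ is caloric and vanishes for $x>0$. By analyticity in $x$, it is zero. Hence $N(0+)=N(\infty)=1$, and (2.11) forces $b=0$. The same argument now gives $\Phi=x_-^2$ for $s<0$, and forward uniqueness extends this to all $s$.

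Thus $F_h\to x_-^2$, which implies $\liminf\min_Jl_h\ge0$. If $\min_Jl_h\ge\delta>0$ along a sequence, then $\mathcal Lx_-^2=-1$ on $J\times(-\infty,\delta)$, which is false. So $t$ is flat. ∎

Flatness does not imply the convergence of (2.1). To obtain it we use a square function estimate for $u$, an idea used for Hölder graphs and flat domains in [4, 11].

**Proposition 2.7.** *Let $g$ be $1/2$-Hölder. Then $J_g(t)<\infty$ for almost every $t$ such that $g(t)=l(t)$ and $0<f(t)<\infty$.*

*Proof.* *Step* 1. At such a time $t$, Proposition 2.6 and Lemma 2.3 give
$$h^{-1/2}u(t+hs,l(t)+\sqrt h\,x)\to2f(t)\,x_-,$$
with convergence of all derivatives on compact subsets of $\{x<0\}$.

We may therefore work on a compact set $E$ of such times with the following two properties. First, $|l(e)-l(e')|\le10^{-3}\sqrt{|e-e'|}$ on $E$. Second, if $e\in E$, $r=l(e)-x\in(0,r_0]$ and $|s-e|\le10^6r^2$, then $(s,x)\in D$ and
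$$cr\le u\le Cr,\qquad c\le-u_x\le C,\qquad|u_{xx}|\le C/r.\tag{2.12}$$
Fix a dyadic $h_1$ with $7\sqrt{h_1}\le r_0$, and form $\mathcal T$ and $\mathcal W$. After splitting $E$, we may assume that its diameter is at most $h_1$.

For $Q\in\mathcal T$, choose $e_Q\in E\cap3Q$ and set
$$R_Q=5Q\times\bigl[l(e_Q)-4|Q|^{1/2},\ l(e_Q)-\tfrac14|Q|^{1/2}\bigr],\qquad a(Q)^2=\frac1{|Q|}\iint_{R_Q}u\,u_{xx}^2 .$$
The boxes $R_Q$ have bounded overlap, since $l(s^*)-x$ is comparable to $|Q|^{1/2}$ on $R_Q$. Put $a(Q)=1$ for $Q\in\mathcal W$.

*Step* 2. We prove that
$$\sum_{Q\in\mathcal T\cup\mathcal W}a(Q)^2|Q|<\infty.\tag{2.13}$$
The heat equation gives the identity
$$u\,u_{xx}^2=\partial_x\bigl(u\,u_xu_{xx}-\tfrac16u_x^3\bigr)-\partial_s(u\,u_x^2).\tag{2.14}$$
Extend $l|_E$ to a function on $\mathbb R$ with $1/2$-Hölder constant $10^{-3}$. For $\varepsilon>0$, let $d(s)=\operatorname{dist}(s,E)+\varepsilon$, and let $\tilde g(s)$ be the mean of the extension over $I(s,d(s))$. Then
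$$|\tilde g'|\le C/\sqrt d,\qquad|\tilde g(s)-l(s^*)|\le10^{-3}\sqrt{2d(s)}.$$

Fix $e_0\in E$ and define
$$\chi(s,x)=\chi_1\Bigl(\frac{\tilde g(s)-x}{\sqrt{d(s)}}\Bigr)\,\chi_2\Bigl(\frac{l(e_0)-x}{\sqrt{h_1}}\Bigr).$$
Here $\chi_1$ increases smoothly from $0$ to $1$ on $[1/100,1/50]$, and $\chi_2$ decreases smoothly from $1$ to $0$ on $[5,6]$.

On the support of $\chi$, the depth $r=l(s^*)-x$ lies between $\sqrt{d(s)}/200$ and $r_0$. So this support is a compact subset of $D$, bounded uniformly in $\varepsilon$, on which (2.12) applies. The derivative $\chi_s$ is $O(1/d)$ and vanishes unless $r\le C\sqrt d$. Integrating (2.14) against $\chi$, we obtain
$$\iint\chi\,u\,u_{xx}^2\le C\iint\bigl(|\chi_x|+r|\chi_s|\bigr)\le C,$$
uniformly in $\varepsilon$. Finally, $\chi=1$ on $R_Q$ when $|Q|\ge\varepsilon$. Letting $\varepsilon\to0$ gives (2.13), since the members of $\mathcal W$ are disjoint.

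*Step* 3. Consider $Z=x-u/u_x$, the zero of the tangent line to $u(s,\cdot)$ at $x$. We have
$$Z_x=\frac{u\,u_{xx}}{u_x^2},\qquad Z_s=-\frac{u_{xx}}{2u_x}+\frac{u\,u_{xxx}}{2u_x^2}.$$
Let $Z_Q$ be its value when $s$ is the center of $Q$ and $x=l(e_Q)-|Q|^{1/2}$. By (2.12), $|Z_Q-l(e_Q)|\le C|Q|^{1/2}$.

On the box $3Q\times[l(e_Q)-2|Q|^{1/2},\,l(e_Q)-\frac12|Q|^{1/2}]$, interior estimates for the caloric function $u_{xx}$ give
$$|u_{xx}|+|Q|^{1/2}|u_{xxx}|\le Ca(Q)|Q|^{-1/2}.$$
Consequently, if $Q'\in\mathcal T$ is a half of $Q$ or a neighbor of the same length,
$$|Z_Q-Z_{Q'}|\le Ca(Q)|Q|^{1/2}.\tag{2.15}$$

Let $Q_k(s)$ be the dyadic interval of length $2^{-k}$ containing $s$. Put $G_k(s)=2^{k/2}|g(s)-Z_{Q_k(s)}|$ if $Q_k(s)\in\mathcal T$, and $G_k(s)=0$ otherwise. We telescope (2.15) along the intervals containing $s$. If $s\in E$, then $Z_{Q_j(s)}\to g(s)$. Otherwise we stop at the member of $\mathcal W$ containing $s$ and use the Hölder continuity of $g$. With $a=0$ outside $\mathcal T\cup\mathcal W$, this gives
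$$G_k(s)\le C\sum_{j\ge k}2^{-(j-k)/2}a(Q_j(s)).$$
By (2.13), $\sum_k\int G_k^2\,ds<\infty$.

If $t\in E$ and $2^{-k-1}<|s-t|\le2^{-k}\le h_1$, then $Q_k(s)\in\mathcal T$ and
$$2^{k/2}|g(s)-g(t)|\le G_k(s)+G_k(t)+Ca(Q_k(t)).$$
Squaring, integrating and summing over $k$, we get $\int_EJ_g(t)\,dt<\infty$. ∎

*Proof of Theorem* 2.1. For a compact interval $I$ with rational endpoints, let $S_I$ be the set of flat times $t$ such that $g_I(s)=l(t)+\Delta(t,s)$ for all $s$ near $t$. By Lemma 2.2, these countably many sets cover all flat times, and in particular $\mathcal R$. On $S_I$ we have $g_I=l$, and $t\in\mathcal R$ if and only if $J_{g_I}(t)<\infty$.

Proposition 2.5 gives mutual absolute continuity on each $\mathcal R\cap S_I$, hence on $\mathcal R$. By Propositions 2.6 and 2.7, almost every $t$ with $f(t)>0$ belongs to $\mathcal R$. So $\omega$ is singular outside $\mathcal R$.

Suppose now that $l$ is locally $1/2$-Hölder. Take for $g$ the restriction of $l$ to $[0,T]$, extended by constants. As in Lemma 2.2, $J_g(t)<\infty$ implies $g(s)-g(t)=o(\sqrt{|s-t|})$, so such a time $t\in(0,T)$ is flat. Propositions 2.5 and 2.7 then apply directly. ∎

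## 3. Examples

The first corollary involves only pointwise conditions on the boundary.

**Corollary 3.1.**

1. *Suppose that for every $t$ outside a countable set there is $\kappa(t)>1/2$ with $l(s)-l(t)=O(|s-t|^{\kappa(t)})$ as $s\to t$. Then $\omega$ is equivalent to Lebesgue measure. This covers every differentiable boundary.*
2. *If $\liminf_{s\to t}(l(s)-l(t))/\sqrt{|s-t|}<0$ for almost every $t$, then $\omega$ is singular.*

*Proof.* For (1), use $|\Delta(t,s)|\le\max_{|r-t|\le2|s-t|}|l(r)-l(t)|$ and the absence of atoms. In case (2), almost no time is flat, so $\mathcal R$ is Lebesgue null. ∎

We recover the transition described in [22], including the critical exponent.

**Corollary 3.2.** *Let $l=\exp(B^H)$, where $B^H$ is a fixed path of a fractional Brownian motion. For almost every path, $\omega$ is equivalent to Lebesgue measure if $H>1/2$, and singular if $H\le1/2$.*

*Proof.* The first case follows from Corollary 3.1(1). For fixed $t$, the Gaussian sequence $2^{kH}(B^H_{t+2^{-k}}-B^H_t)$ is stationary and its correlations tend to zero. It is therefore a.s. smaller than $-1$ infinitely often. If $H\le1/2$, Fubini's theorem and Corollary 3.1(2) conclude. ∎

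## 4. Application to Bessel and Cox–Ingersoll–Ross processes

Let $X$ be the Cox–Ingersoll–Ross process
$$dX_t=(a+bX_t)\,dt+c\sqrt{X_t}\,dB_t,\qquad a>0,\ b\in\mathbb R,\ c>0,$$
started from $x_0\ge0$, and set $\delta=4a/c^2$. Away from zero, $Y=2\sqrt X/c$ solves
$$dY_t=\Bigl(\frac{\delta-1}{2Y_t}+\frac b2Y_t\Bigr)dt+dB_t.$$
For $b=0$, the process $Y$ is a Bessel process of arbitrary dimension $\delta>0$.

**Proposition 4.1.** *Let $L$ be continuous and positive, with $L(0)>x_0$, and put $l=2\sqrt L/c$. Then Theorem 2.1 holds for the law of $\inf\{t>0;\ X_t\ge L(t)\}$, with $\mathcal R$ defined from $l$.*

*Proof.* This time is the hitting time of $l$ by $Y$. We show that its law has the same null sets as $\omega$. Let $V$ be either $Y$ or $B$, with hitting time $\tau$, and let $A\subset(0,\infty)$ be a Borel set. Since $l$ is positive and continuous, $\{\tau\in A\}$ is the union, over rational $s>0$ and integers $k$, of the events
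$$\{s<\tau\le k,\ \tau\in A,\ V\text{ stays in }(1/k,k)\text{ on }[s,\tau]\}.$$
By Girsanov's theorem, the probability of this event given $\tau>s$ and $V_s=x$ is positive for $Y$ if and only if it is positive for $B$.

It remains to see that, for both processes, the law of $V_s$ on $\{\tau>s\}$ is equivalent to Lebesgue measure on $(0,l(s))$. It is absolutely continuous because $V_s$ has a density. For small $s'>0$, the event $\{\tau>s',\ V_{s'}>0\}$ has positive probability. Girsanov's theorem on $[s',s]$, together with the positivity of the density of Brownian motion killed at $0$ and at $l$, then gives the other direction. ∎

## Appendix: A criterion for absolute continuity

The following statement is a form of the dichotomy of Kakutani and of Kabanov, Liptser and Shiryaev [20, Chapter VII]. Related criteria are due to Orponen [18].

**Proposition A.1.** *Let $\omega$ be a finite measure on $\mathbb R$, and let $I_k=I(t,2^{-k})$. Let $\alpha_k(t)$ be the supremum of $|\int\varphi\,d\omega|/\omega(I_k)$ over the $2^k$-Lipschitz functions $\varphi$ supported in $I_k$ with $\int\varphi\,ds=0$. Let $A$ be the set of $t$ which satisfy Lemma 2.3(2) and $\sum_k\alpha_k(t)^2<\infty$. Then $\omega(I_k)/|I_k|$ has a limit in $(0,\infty)$, both for $\omega$-a.e. and for Lebesgue-a.e. $t\in A$.*

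*Proof.* Let $\varphi_{k,j}(s)=(1-|2^ks-j|)_+$ and $M(k,j)=2^k\int\varphi_{k,j}\,d\omega$. Then
$$M(k,j)=\tfrac14M(k+1,2j-1)+\tfrac12M(k+1,2j)+\tfrac14M(k+1,2j+1).$$
Under a measure $\mathbf P$, let $j_0$ be distributed according to counting measure on $\mathbb Z$. Let the increments $j_{k+1}-2j_k$ be independent and equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Then $M_k=M(k,j_k)$ is a martingale. Let $\mathbf Q$ be the measure with density $M_k$ on $\mathcal F_k=\sigma(j_0,\dots,j_k)$ for every $k$.

The limit $t=\lim2^{-k}j_k$ satisfies $|t-2^{-k}j_k|\le2^{-k}$. We have $\mathbf P(j_k=j)=2^{-k}$ and $\mathbf Q(j_k=j)=\int\varphi_{k,j}\,d\omega$. So the law of $t$ is Lebesgue measure under $\mathbf P$ and $\omega$ under $\mathbf Q$.

Put $\xi_k=M_{k+1}/M_k-1$, with $\xi_k=0$ if $M_k=0$. Let $a_k\le3$ be the largest of the three possible values of $|\xi_k|$ given $\mathcal F_k$. Under both measures, the conditional mean of $\xi_k$ lies in $[0,a_k^2]$ and its conditional variance is at most $a_k^2$. Hence $\sum\xi_k$ and $\sum\xi_k^2$ converge a.e. on $\{\sum a_k^2<\infty\}$, under both measures.

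On $\{t\in A\}$, Lemma 2.3(2) gives $M_k\sim\omega(I_k)/|I_k|$, and all the $M_k$ are positive. The test functions $2\varphi_{k+1,j'}-\varphi_{k,j_k}$, with $|j'-2j_k|\le1$, show that $a_k\le C\alpha_{k-1}(t)$ for large $k$. Therefore $M_k=M_0\prod_{i<k}(1+\xi_i)$ has a finite positive limit a.e. on $\{t\in A\}$, under $\mathbf P$ and under $\mathbf Q$. ∎

## References

1. Azzam, J., Hofmann, S., Martell, J. M., Mayboroda, S., Mourgoglou, M., Tolsa, X. and Volberg, A. (2016). Rectifiability of harmonic measure. *Geom. Funct. Anal.* **26**.
2. Blanchet, A., Dolbeault, J. and Monneau, R. (2006). On the continuity of the time derivative of the solution to the parabolic obstacle problem with variable coefficients. *J. Math. Pures Appl.* **85**.
3. Blank, I. (2001). Sharp results for the regularity and stability of the free boundary in the obstacle problem. *Indiana Univ. Math. J.* **50**.
4. Bortz, S., Hofmann, S., Martell, J. M. and Nyström, K. (2025). Solvability of the $L^p$ Dirichlet problem for the heat equation is equivalent to parabolic uniform rectifiability in the case of a parabolic Lipschitz graph. *Invent. Math.* **239**.
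5. Caffarelli, L., Petrosyan, A. and Shahgholian, H. (2004). Regularity of a free boundary in parabolic potential theory. *J. Amer. Math. Soc.* **17**.
6. Cheng, L., Chen, X., Chadam, J. and Saunders, D. (2006). Analysis of an inverse first passage problem from risk management. *SIAM J. Math. Anal.* **38**.
7. Daniels, H. E. (1969). The minimum of a stationary Markov process superimposed on a U-shaped trend. *J. Appl. Probab.* **6**.
8. Deaconu, M. and Herrmann, S. (2013). Hitting time for Bessel processes—walk on moving spheres algorithm (WoMS). *Ann. Appl. Probab.* **23** 2259–2289.
9. Deaconu, M. and Herrmann, S. Simulation of hitting times for Bessel processes with non integer dimension. arXiv:1401.4843.
10. Herrmann, S. and Zucca, C. Exact simulation of the first-passage time of diffusions. arXiv:1705.06881.
11. Hofmann, S., Lewis, J. L. and Nyström, K. (2004). Caloric measure in parabolic flat domains. *Duke Math. J.* **122**.
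12. Kaufman, R. and Wu, J.-M. (1980). Singularity of parabolic measures. *Compositio Math.* **40**.
13. Khurana, D., Desmettre, S. and Buckwar, E. Exact simulation of the first-passage time of SDEs to time-dependent thresholds. arXiv:2412.13060.
14. Lerche, H. R. (1986). *Boundary Crossing of Brownian Motion*. Lecture Notes in Statistics **40**. Springer.
15. Lewis, J. L. and Murray, M. A. M. (1995). The method of layer potentials for the heat equation in time-varying domains. *Mem. Amer. Math. Soc.* **114**.
16. Lewis, J. L. and Silver, J. (1988). Parabolic measure and the Dirichlet problem for the heat equation in two dimensions. *Indiana Univ. Math. J.* **37**.
17. McMillan, J. E. (1969). Boundary behavior of a conformal mapping. *Acta Math.* **123**.
18. Orponen, T. (2019). Absolute continuity and α-numbers on the real line. *Anal. PDE* **12**.
19. Peskir, G. (2002). On integral equations arising in the first-passage problem for Brownian motion. *J. Integral Equations Appl.* **14**.
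20. Shiryaev, A. N. (1996). *Probability*, 2nd ed. Springer.
21. Strassen, V. (1967). Almost sure behavior of sums of independent random variables and martingales. *Proc. Fifth Berkeley Symp. Math. Statist. Probab.* **2**.
22. Taillefumier, T. and Magnasco, M. O. (2013). A phase transition in the first passage of a Brownian process through a fluctuating boundary with implications for neural coding. *Proc. Natl. Acad. Sci. USA* **110**.
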